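\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Circular cones carry only finitely many independent harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which harmonic functions in $\R^{3}$ vanish on the cone $x_1^{2}+x_2^{2}=2x_3^{2}$? Mangoubi and Weller Weiser conjectured that they form a finite dimensional space. We prove that this space has dimension exactly three. Equivalently, $P_2$ divides the associated Legendre function $P_l^m$ only for $(l,m)=(2,0)$ and $(5,2)$. We also prove finite dimensionality for every circular cone, whatever its aperture. In particular, only finitely many linearly independent spherical harmonics vanish on a given circle of latitude other than the equator. The proofs compare the real and the $p$-adic sizes of the derivative of $P_l^m$ at a root.
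\end{abstract}

\section{Introduction}

\subsection{Background}

For a subset $Z$ of the unit ball $B_1\subset\R^{3}$, let $\mathcal{H}(Z)$ be the space of harmonic functions in $B_1$ which vanish on $Z$. If $Z$ is the circular cone $\{x_3=\xi|x|\}$, separation of variables reduces the study of $\mathcal{H}(Z)$ to the equation
\begin{equation}\label{eq:main}
P_l^m(\xi)=0
\end{equation}
in two integer unknowns $0\le m\le l$ (see \cite{Armitage} and \S\ref{sec:cones}). Here $P_l$ is the Legendre polynomial and $P_l^m=(1-x^2)^{m/2}\,d^mP_l/dx^m$. The right circular harmonic cone corresponds to the roots $\xi=\pm1/\sqrt3$ of $P_2$. There the solutions $(2,0)$ and $(5,2)$ are known, and Agranovsky asked whether there is one with $l>5$ (see \cite{Gichev,ND}). Equation \eqref{eq:main} has been approached from several sides.

The oldest is the zonal case $m=0$, which goes back to Stieltjes. For $\xi=1/\sqrt3$ it was settled by Holt \cite{Holt} and Ille \cite{Ille}. For general $\xi\neq0$, Kadets and Mangoubi \cite{KM} showed that there are finitely many solutions with $m=0$. In recent preprints Deng proves that there is at most one \cite{DengRoots}, and that $P_l$ is irreducible apart from the trivial factor $x$ \cite{Deng}.

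Second, Mangoubi and Weller Weiser \cite{MWW} treated $\xi=1/\sqrt3$ for each fixed order by a dyadic method. Their main theorem says that an odd $m$ admits no $l$, and that an even $m$ admits at most one. They conjectured that the total number of solutions is finite.

Third, Nguyen-Dang \cite{ND} extended Deng's method to orders which grow with the degree. He obtains irreducibility of $d^mP_l/dx^m$, apart from the factor $x$, when $\lfloor\frac{l-m}{2}\rfloor$ is large and at least $8m$. He also shows that for $\xi=1/\sqrt3$ a solution with large $l$ satisfies $23m>4(l-1)$. This leaves open, roughly, the range $4/23<m/l<\sqrt{2/3}$.

Last, there is the geometric side. Greilhuber \cite{Greilhuber} proved that $\mathcal{H}(Z)$ is finite dimensional for a generic quadratic harmonic cone, a result which does not cover the circular one. Bourgain and Rudnick \cite{BR} proved that only finitely many independent eigenfunctions of the flat two dimensional torus vanish on a fixed curved arc. The corresponding question for a circle of latitude on the sphere, stated in \cite[\S1.1]{MWW}, asks whether \eqref{eq:main} has finitely many solutions for every $\xi\ne0$.

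In this paper we solve \eqref{eq:main} completely for $\xi=1/\sqrt3$, and we prove finiteness for every $\xi\neq0$. No restriction is placed on the order $m$.

\subsection{Results and Methods}

\subsubsection{Main Results}

The first theorem proves the conjecture of \cite{MWW} and answers Agranovsky's question in the negative.

\begin{thm}\label{thm:exact}
Let $0\le m\le l$ be integers. Then $P_l^m(1/\sqrt3)=0$ if and only if $(l,m)=(2,0)$ or $(l,m)=(5,2)$.
\end{thm}

The second theorem shows that finiteness holds for all apertures.

\begin{thm}\label{thm:finite}
Let $\xi\in(-1,1)$, $\xi\ne0$. Then there are only finitely many pairs of integers $0\le m\le l$ with $P_l^m(\xi)=0$.
\end{thm}

The value $\xi=0$ has to be excluded, since $P_l^m(0)=0$ whenever $l-m$ is odd.

\subsubsection{Method}

The argument has three steps. In the first we attach to a solution of \eqref{eq:main} a nonzero algebraic number $K$, which is a normalized square of the derivative of $P_l^m$ at $\xi$. In the second we bound $K$ from below using the Legendre equation. For $\xi=1/\sqrt3$ the number $K$ is rational and is at least of the order of $6^l$. In the third step we bound the exponent of each prime in $K$. These bounds keep $K$ below $e^{8l/5+o(l)}$, and $8/5<\log 6$. For a general $\xi$, an elementary height inequality shows that the worst case has $5$ in place of $6$, and we still have $8/5<\log5$.

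The idea of comparing the real and $p$-adic sizes of the derivative at a root is used by Deng \cite{Deng} and by Nguyen-Dang \cite{ND}. Our Lemma~\ref{lem:moment} is a version of their moment estimates (\cite[Lemma 3.3]{Deng}, \cite[\S2]{ND}). That estimate deteriorates as $m$ grows. To reach all orders we combine it with two estimates whose loss depends only on $l-m$. One of them, Lemma~\ref{lem:DR}, is an instance of the theorem of Dwork and Robba \cite{DR} on $p$-adic differential equations, and we prove it directly. The other, Lemma~\ref{lem:gen}, comes from a generating function. For Theorem~\ref{thm:exact} we also refine the congruences of \cite{MWW} from modulus $8$ to modulus $32$. This leaves fifteen pairs besides the two solutions, and we exclude them by hand.

\subsubsection{Secondary Results}

In terms of harmonic functions the two theorems read as follows.

\begin{cor}\label{cor:three}
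Let $f=x_1^2+x_2^2-2x_3^2$ and $Z=\{f=0\}\cap B_1$. Then
\[
\mathcal{H}(Z)=\operatorname{span}\left\{f,\ x_1x_2x_3f,\ (x_1^2-x_2^2)x_3f\right\}.
\]
\end{cor}

\begin{cor}\label{cor:cones}
Let $d\ge3$ be odd and $0<|\xi|<1$. The harmonic functions in the unit ball of $\R^d$ which vanish on the cone $\{x_d=\xi|x|\}$ form a finite dimensional space of polynomials.
\end{cor}

\begin{cor}\label{cor:sphere}
Let $\gamma\subset S^2$ be an arc of a circle which is not a great circle. The Laplace eigenfunctions which vanish on $\gamma$ span a finite dimensional space.
\end{cor}

Corollary~\ref{cor:cones} fails for $d=4$, where infinitely many of the zonal harmonics $\sin((k+1)\theta)/\sin\theta$ vanish at $\theta=\pi/3$.

\section{Step 1: A number attached to a root}\label{sec:step1}

\begin{notation}
Given $0\le m\le l$, define $A,B,a,b$ and $\delta\in\{0,1\}$ by
\[
A=l-m=2a+\delta,\qquad B=l+m=2b+\delta .
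\]
Thus $l=a+b+\delta$ and $m=b-a$. We put
\[
c=\delta+\frac12,\qquad N=\frac{B!}{A!},\qquad R_n=\frac{n!}{(\lfloor n/2\rfloor!)^2}\,.
\]
For a prime $p$ we write $v_p$ for the $p$-adic valuation and $\lambda_p(n)=\lfloor\log_pn\rfloor$.
\end{notation}

By Legendre's formula for $v_p(n!)$,
\begin{equation}\label{eq:vR}
v_p(R_n)=\#\left\{j\ge1:\lfloor n/p^j\rfloor\text{ is odd}\right\}\le\lambda_p(n)\qquad(n\ge1).
\end{equation}
We work with the Holt--Ille polynomial of \cite[\S2]{MWW},
\begin{equation}\label{eq:H}
H(z)=H_{a,b}(z)=\sum_{k\ge0}\binom ak\binom bk\frac{z^k}{R_{2k+\delta}}={}_2F_1\left(-a,-b;c;\frac z4\right).
\end{equation}
For fixed $\delta$ this formula makes sense for all $a,b\ge0$ and is symmetric in $a$ and $b$. We have $H(0)=1$, and the hypergeometric equation reads
\begin{equation}\label{eq:ode}
z(4-z)H''+\big(4c+(a+b-1)z\big)H'-abH=0 .
\end{equation}
The next two lemmas are proved in \S\ref{sec:aux}.

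\begin{lem}\label{lem:PH}
For $x\in(-1,1)$ and $z=4x^2/(x^2-1)$,
\[
P_l^m(x)^2=N\,R_AR_B\,(-z)^{\delta}(4-z)^{-l}H(z)^2 .
\]
\end{lem}

\begin{lem}\label{lem:series}
We have
\[
\sum_{j\ge0}R_{2j+\delta}H_{j,b}(z)\,t^j=(1-4t)^{-c-b}\big(1-(4-z)t\big)^b .
\]
Both $R_AH$ and $R_BH$ belong to $\Z[z]$.
\end{lem}

The polynomial $d^mP_l/dx^m$ is the orthogonal polynomial of degree $A$ for the weight $(1-x^2)^m$. Its roots are simple and lie in $(-1,1)$, and exactly $a$ of them are positive. By Lemma~\ref{lem:PH}, the map $x\mapsto4x^2/(x^2-1)$ sends these positive roots bijectively onto the roots of $H$. The roots of $H$ are therefore simple and negative.

From now on $\xi\in(0,1)$ is a root of $P_l^m$, so that $a\ge1$. We define
\begin{equation}\label{eq:K}
\zeta=\frac{4\xi^2}{\xi^2-1},\qquad K=R_AR_B\,H'(\zeta)^2 .
\end{equation}
Then $K$ is a nonzero element of the number field $\Q(\zeta)$. For $\xi=1/\sqrt3$ we have $\zeta=-2$.

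\section{Step 2: The real size of $K$}

Put $Q(x)=l(l+1)(1-x^2)-m^2$ and $D=(1-x^2)\frac{d}{dx}$. The Legendre equation for $P=P_l^m$ is $D^2P+QP=0$. The two arguments in this section are of a classical kind (compare \cite[\S6.2, \S7.3]{Szego}).

\begin{lem}\label{lem:Q}
$Q(\xi)\ge3(m+1)(1+\xi^2)-1$. In particular $Q(\xi)\ge2$.
\end{lem}

\begin{proof}
The function $g=\sqrt{1-x^2}\,P$ satisfies $g''+Wg=0$ with $W=(Q+1)/(1-x^2)^2$. Write $g=(x-\xi)f$. The equation and its derivative at $\xi$ give $f'(\xi)=0$ and $3f''(\xi)=-W(\xi)f(\xi)$. Since $f$ is the product of $(1-x^2)^{(m+1)/2}$ and a polynomial with only real roots,
\[
\frac{W(\xi)}3=-\Big(\frac{f'}{f}\Big)'(\xi)\ge\frac{m+1}2\left(\frac1{(1-\xi)^2}+\frac1{(1+\xi)^2}\right)=\frac{(m+1)(1+\xi^2)}{(1-\xi^2)^2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:real}
\[
K\ge\frac{(4-\zeta)^{l-1}}{4(-\zeta)^{1+\delta}}\cdot\frac{2\xi}{1+\xi^2}\cdot\frac{Q(\xi)}{2l+1}\,.
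\]
\end{prop}

\begin{proof}
Let $E=(DP)^2+QP^2$. Then $E'=Q'P^2=-2l(l+1)xP^2$ and $E(1)=0$. Since $0<Q(\xi)\le l(l+1)(1-\xi^2)$, we get
\[
\int_\xi^1P^2\,dx\le\frac{E(\xi)}{2l(l+1)\xi}\le\frac{1-\xi^2}{2\xi}\cdot\frac{E(\xi)}{Q(\xi)}\,.
\]
On $[0,\xi]$ we have $Q>0$ and $(E/Q)'=-Q'(DP)^2/Q^2\ge0$. Hence $P^2\le E/Q\le E(\xi)/Q(\xi)$ there. Together with the standard norm formula this gives
\[
\frac N{2l+1}=\int_0^1P^2\,dx\le\frac{1+\xi^2}{2\xi}\cdot\frac{E(\xi)}{Q(\xi)}\,.
\]
Finally, $(Dz)^2=4(-z)(4-z)$ for $z=4x^2/(x^2-1)$. So Lemma~\ref{lem:PH} gives $E(\xi)=DP(\xi)^2=4N(-\zeta)^{1+\delta}(4-\zeta)^{1-l}K$.
\end{proof}

\section{Step 3: The $p$-adic size of $K$}

In this section we fix a prime $p$ and an embedding of $\Q(\zeta)$ into $\overline{\Q}_p$. We write $v=v_p$, $\lambda=\lambda_p$ and $|\cdot|=p^{-v(\cdot)}$. The Gauss norm $\|f\|$ of a polynomial is the largest absolute value of its coefficients. It is multiplicative, and so it extends to rational functions. By Lemma~\ref{lem:series} and $H(0)=1$,
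\begin{equation}\label{eq:gauss}
\|H\|\ge1,\qquad|R_A|\,\|H\|\le1,\qquad|R_B|\,\|H\|\le1 .
\end{equation}
We say that $p$ is \emph{good} (for the chosen embedding) if $p$ is odd and $|\zeta|=|4-\zeta|=1$.

\subsection{An estimate at every prime}

\begin{lem}\label{lem:moment}
\[
\left|\tfrac12\zeta R_AR_BH'(\zeta)\right|\,\|H\|\ge
\begin{cases}
|4-\zeta|^{a}\,p^{-\lambda(B)}&\text{if }|4-\zeta|\ge1,\\
|4-\zeta|^{-1}\,p^{-\lambda(2l-1)}&\text{if }|4-\zeta|<1.
\end{cases}
\]
\end{lem}

The proof uses the variable $s=(1-x^2)/4=1/(4-z)$. Put
\[
s_0=\frac1{4-\zeta},\qquad G(s)=s^aH(4-1/s),\qquad Y(s)=\frac{G(s)}{s-s_0},
\]
and for a polynomial $f(s)$ let $M(f)=\int_0^1(1-4s)^\delta s^mf(s)\,dx$. The classical formula for the weights of Gaussian quadrature takes the following form, which we verify in \S\ref{sec:aux}.

\begin{lem}\label{lem:quad}
$M(s^aY)=s_0^aM(Y)$ and $\ \zeta R_AR_BH'(\zeta)\,M(s^aY)=-2$.
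\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:moment}]
The beta integral gives $\int_0^1s^jdx=1/R_{2j+1}$. Thus the identities of Lemma~\ref{lem:quad} hold in $\Q(\zeta)$. Moreover, by \eqref{eq:vR},
\[
|M(f)|\le p^{\lambda(2(m+\delta+\deg f)+1)}\|f\|\qquad\text{for }f\in\Q(\zeta)[s].
\]
Now $\deg Y=a-1$, and $\|Y\|=\|H\|/\max(1,|s_0|)$ because $\|G\|=\|H\|$. If $|s_0|\le1$, we use $2(m+\delta+a-1)+1\le B$ and get
\[
|M(s^aY)|=|s_0|^a|M(Y)|\le|s_0|^ap^{\lambda(B)}\|H\| .
\]
If $|s_0|>1$, we use $2(m+\delta+2a-1)+1=2l-1$ and get $|M(s^aY)|\le|s_0|^{-1}p^{\lambda(2l-1)}\|H\|$. Both cases now follow from the second identity of Lemma~\ref{lem:quad}.
\end{proof}

By \eqref{eq:gauss}, the square of the left hand side in Lemma~\ref{lem:moment} is at most $|\zeta/2|^2|K|$. Since $\max(1,|4-\zeta|)=\max(1,|\zeta|)$, we obtain for every prime
\begin{equation}\label{eq:crude}
|K|\ge|2/\zeta|^2\,(2l)^{-2}\max(1,|\zeta|)^{2a}.
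\end{equation}

\subsection{Two estimates at good primes}

\begin{lem}\label{lem:DR}
If $p$ is good, then $|H'(\zeta)|\ge p^{-\lambda(a)}\|H\|$.
\end{lem}

\begin{proof}
Let $\mathcal{O}$ be the ring of elements of $\Q(z)$ of Gauss norm at most $1$. Consider the power series in $t$
\[
f(t)=\frac{H(z+t)}{H(z)},\qquad\omega(t)=\Big(1+\frac tz\Big)^{-c}\Big(1+\frac t{z-4}\Big)^{l-1/2}.
\]
Both lie in $1+t\,\mathcal{O}[[t]]$. For $f$ this holds because $\|H^{(j)}/j!\|\le\|H\|$. For $\omega$ it holds because $p$ is odd, so that the exponents lie in $\Z_p$.

Replace $z$ by $z+t$ in \eqref{eq:ode} and regard the result as a differential equation in $t$. Then $f$ is a solution, and $\omega$ solves the first order equation satisfied by the Wronskian. By reduction of order,
\[
g(t)=f(t)\int_0^t\frac{\omega}{f^2}=\sum_{j\ge1}g_j(z)\,t^j
\]
is the solution with $g(0)=0$ and $g'(0)=1$. This formula shows that $\|g_j\|\le p^{\lambda(j)}$.

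On the other hand, solving the equation recursively shows that each $g_j$ is a polynomial divided by a power of $z(4-z)$. We may therefore put $z=\zeta$, and $|g_j(\zeta)|\le\|g_j\|$ since $p$ is good. As $H(\zeta)=0$, uniqueness of the solution gives
\[
H(\zeta+t)=H'(\zeta)\sum_{j=1}^ag_j(\zeta)\,t^j .
\]
The left hand side has Gauss norm $\|H\|$, since $|\zeta|=1$. Hence $\|H\|\le p^{\lambda(a)}|H'(\zeta)|$.
\end{proof}

\begin{lem}\label{lem:gen}
If $p$ is good, then $v\big(R_AH'(\zeta)\big)\le\lambda(A)$.
\end{lem}

\begin{proof}
Put $y=4-\zeta$, and let $\varphi(t)=(1-4t)^{-c-b}(1-yt)^b=\sum u_jt^j$. By Lemma~\ref{lem:series}, $u_j=R_{2j+\delta}H_{j,b}(\zeta)$, so that $u_0=1$ and $u_a=0$. The series $\varphi$ is annihilated by
\[
\mathcal{L}=(1-4t)(1-yt)\frac d{dt}-(4c+b\zeta-4cyt).
\]
Let $\Phi=\sum_{j<a}u_jt^j=\varphi+O(t^{a+1})$. Then $\mathcal{L}\Phi$ is a polynomial of degree at most $a$ which is divisible by $t^a$. Thus $\mathcal{L}\Phi=\kappa t^a$, where
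\[
\kappa=4y(a-1+c)u_{a-1}=y\,aR_AH_{a-1,b}(\zeta)=-y\,\zeta R_AH'(\zeta).
\]
In the last step we used the identity $zH'=a(H-H_{a-1,b})$, which is read off from \eqref{eq:H}.

We now solve $\mathcal{L}\Phi=\kappa t^a$ in Laurent series in $1/t$. The series
\[
\chi=\Big(1-\frac1{4t}\Big)^{-c-b}\Big(1-\frac1{yt}\Big)^b
\]
and its inverse have $p$-integral coefficients. The rational function $\varphi'/\varphi$ equals $\chi'/\chi-c/t$. Hence, if we write $\Phi/\chi=\sum_{j<a}e_jt^j$ with $j$ running over all integers below $a$, the equation becomes
\[
\sum_{j<a}(j+c)e_jt^{j-1}=\frac{\kappa\,t^a}{(1-4t)(1-yt)\,\chi}\,.
\]
Since $4y$ is a unit, every coefficient on the right has absolute value at most $|\kappa|$. For $0\le j<a$ the number $2(j+c)$ is a positive integer not exceeding $A$, so $|e_j|\le p^{\lambda(A)}|\kappa|$. The constant term of $\Phi=\chi\sum e_jt^j$ is a combination of $e_0,\dots,e_{a-1}$ with $p$-integral coefficients, and it equals $1$. Therefore $1\le p^{\lambda(A)}|\kappa|=p^{\lambda(A)}|R_AH'(\zeta)|$.
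\end{proof}

\subsection{The exponent of a good prime in $K$}

\begin{prop}\label{prop:good}
Let $p$ be good. Then
\begin{align}
v(K)&\le\lambda(a)+\lambda(B),\label{eq:U1}\\
v(K)&\le2\lambda(a)+v(R_AR_B).\label{eq:U2}
\end{align}
Assume moreover that $p^2>B$, that $p$ is unramified in $\Q(\zeta)$, and that $p$ lies in the set
\[
J=\big(\max(\tfrac A2,\tfrac B4),\,\min(A,\tfrac B3)\big]\ \cup\ \big(\max(A,\tfrac B3),\,\tfrac B2\big].
\]
Then $v(K)\le\lambda(a)+\lambda(B)-1$. If $p$ lies in the first of the two intervals, then also $v(R_AH'(\zeta))\le\lambda(A)-1$.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:moment} and \ref{lem:DR} give $p^{-\lambda(B)}\le|R_AR_BH'(\zeta)|\,\|H\|\le p^{\lambda(a)}|K|$, which is \eqref{eq:U1}. Inequality \eqref{eq:U2} follows from Lemma~\ref{lem:DR} and $\|H\|\ge1$.

Under the additional assumptions $\lambda(a)=0$ and $\lambda(B)=1$. In the second interval $\lfloor A/p\rfloor=0$ and $\lfloor B/p\rfloor=2$. So $v(R_AR_B)=0$, and \eqref{eq:U2} gives $v(K)\le0$. In the first interval $\lfloor A/p\rfloor=1$ and $\lfloor B/p\rfloor=3$. So $v(R_A)=v(R_B)=\lambda(A)=1$, and \eqref{eq:U1} reads $2+2v(H'(\zeta))\le1$. As $p$ is unramified, $v(H'(\zeta))$ is an integer, and hence it is at most $-1$. This gives both claims.
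\end{proof}

\section{Proof of Theorem \ref{thm:exact}: The degree modulo $32$}\label{sec:dyadic}

Throughout \S\S\ref{sec:dyadic}--\ref{sec:small} we assume that $P_l^m(1/\sqrt3)=0$, that is, $H(-2)=0$. Lemma~\ref{lem:Q} gives
\begin{equation}\label{eq:range}
Q(\xi)=\tfrac23l(l+1)-m^2\ge4m+3,\qquad\text{and hence}\qquad m<\sqrt{2/3}\;l<\tfrac9{11}l .
\end{equation}
Mangoubi and Weller Weiser \cite[\S3, \S4.1, \S5.1]{MWW} proved that $m$ is even, that $l\equiv2\pmod8$ if $m\equiv0\pmod4$, and that $l\equiv5\pmod8$ if $m\equiv2\pmod4$. In both cases $a$ and $b$ are odd and $ab\equiv1+2\delta\pmod4$. We carry their computation two binary digits further.

\begin{prop}\label{prop:32}
If $m\equiv0\pmod4$, then $l\equiv2\pmod{32}$. If $m\equiv2\pmod4$, then $l\equiv5\pmod{32}$. In both cases $v_2(H'(-2))=-1$.
\end{prop}

\begin{proof}
Let $\sigma_k=\binom ak\binom bk(-2)^k/R_{2k+\delta}$ be the $k$-th term of $H(-2)$, and put $X_k=(a-k)(b-k)$. Then
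\begin{equation}\label{eq:ratio}
\sigma_0=1,\qquad\sigma_{k+1}=-\frac{X_k}{(k+1)(2k+1+2\delta)}\,\sigma_k .
\end{equation}
Also $v_2(\sigma_k)\ge v_2(k!)$, because $2^k/R_{2k+\delta}=k!/(2k-1+2\delta)!!$. Since $\sigma_1$ is a dyadic unit and $\sigma_k$ is even for $k\ge2$, the sum $-2H'(-2)=\sum k\sigma_k$ is a unit. This proves the last claim.

We have $v_2(\sigma_4)\ge3$ and $X_4\equiv5(9+2\delta)\pmod4$, so $32$ divides $\sigma_4+\sigma_5$. Likewise $v_2(\sigma_6)\ge4$ and $X_6$ is odd, so $32$ divides $\sigma_6+\sigma_7$. It also divides $\sigma_k$ for $k\ge8$. Therefore
\[
S:=\sigma_0+\sigma_1+\sigma_2+\sigma_3\equiv0\pmod{32}.
\]

Case (i): $l=8u+2$ and $m^2=16w$. Here $X_k=(4u+1-k)^2-4w$, and
\[
\frac S4=w-2u-4u^2+\frac{X_0}{45}(4u^2-w)(7+4u-8u^2+2w).
\]
The integer $w$ is a square. If $4\mid w$, the last summand is congruent to $4u^2-w$ modulo $8$, so $S/4\equiv-2u\pmod8$. If $w\equiv1\pmod8$, then $X_0\equiv45\pmod 8$ and the last summand is congruent to $(4u^2-1)(1+4u)\equiv-1$. So $S/4\equiv-2u(1+2u)\pmod8$. Either way $4\mid u$.

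Case (ii): $l=8u+5$ and $m^2=4(1+8w)$. Here $X_k=(4u+2-k)^2-1-8w$, and
\[
\frac S8=\frac{w-2u(u+1)}3+\frac{X_0}{315}(u+2u^2-w)(11-8u^2+4w).
\]
Modulo $4$ this is $3w+3(u+2u^2-w)=3u(1+2u)$. Again $4\mid u$.
\end{proof}

\section{Proof of Theorem \ref{thm:exact}: The case of $l\ge66$}

\subsection{Two inequalities}

Assume that $l\ge66$ and put
\[
n=a+b,\qquad r=\frac{Q(\xi)}{2l+1},\qquad\rho=\frac b{a+1}\,.
\]
Then $n\ge66$ by Proposition~\ref{prop:32}, and $\frac12\le\rho\le B/A$. Since $96/\sqrt3<56$, Proposition~\ref{prop:real} gives
\begin{equation}\label{eq:lower}
K\ge3^\delta\,6^n\,r/56 .
\end{equation}

We use two facts about primes. Rosser and Schoenfeld \cite[Theorem 12]{RS} proved that $\operatorname{lcm}(1,\dots,k)<e^{1.03883k}$ for all $k\ge1$. Set $\eta=1.039$. As $p^{\lambda_p(k)}\ge(k+1)/p$, it follows that
\begin{equation}\label{eq:Lambda}
\Lambda(k):=\prod_{p\ge5}p^{\lambda_p(k)}\le\frac{6e^{\eta k}}{(k+1)^2}\,.
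\end{equation}
Nagura \cite{Nagura} proved that for every integer $k\ge25$ there is a prime in $(k,6k/5]$. Hence for every real $x>22$ the interval $(x,4x/3]$ contains a prime which is at least $29$. (Take $29$ itself if $x<25$, and use $k=\lceil x\rceil$ otherwise.)

If $l/3<m\le l/2$, then $2A<B\le3A$ and $B>88$. In this case the first interval of $J$ is $(B/4,B/3]$. We let $q\ge29$ be a prime in it, and note that $q^2>B$. For all other $m$ we put $q=1$.

\begin{prop}\label{prop:two}
Let $E_1=0.233n-0.52m$ and $E_2=0.691m-0.287n$. Then
\begin{align}
q\,r\,e^{E_1}&\le56\,(1+\rho)^2/\rho,\label{eq:I}\\
q^2r\,e^{E_2}&\le112\,(1+\rho)^2\max\big(1,\tfrac13\sqrt{B/A}\big).\label{eq:II}
\end{align}
\end{prop}

\begin{proof}
The numbers $K$ and $L=R_A|H'(-2)|$ (with the real absolute value) are positive rationals, and $K=L^2R_B/R_A$. We bound them prime by prime.

By \eqref{eq:vR}, $v_2(R_A)$ is the number of binary ones of $a$. So $2^{v_2(R_A)}\le a+1$, and similarly $2^{v_2(R_B)}\le b+1$. With Proposition~\ref{prop:32} this gives
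\[
2^{v_2(K)}\le\frac{(a+1)(b+1)}4,\qquad2^{v_2(L)}\le\frac{a+1}2\,.
\]
For $p=3$ we have $|4-\zeta|_3=1/3$. Lemma~\ref{lem:moment} and \eqref{eq:gauss} give
\[
3^{v_3(K)}\le\frac{(2l-1)^2}9,\qquad3^{v_3(L)}\le\frac{2l-1}3\,.
\]
Every prime $p\ge5$ is good.

We apply Proposition~\ref{prop:good} and \eqref{eq:Lambda}, together with $2l-1<2(n+1)$, $(B+1)^2>4b(b+1)$ and $e^\eta<3$. This gives
\[
qK\le\frac{(a+1)(b+1)(2l-1)^2}{36}\,\Lambda(a)\Lambda(B)\le3^\delta\,\frac{(n+1)^2}{(a+1)b}\,e^{\eta(a+2b)}.
\]
The last fraction equals $(1+\rho)^2/\rho$, and $a+2b=(3n+m)/2$. Since $n\log6-\eta(3n+m)/2\ge E_1$, comparison with \eqref{eq:lower} proves \eqref{eq:I}.

In the same way, Lemma~\ref{lem:gen} and Proposition~\ref{prop:good} give
\[
qL\le\frac{(a+1)(2l-1)}6\,\Lambda(2a+1)\le\frac{1+\rho}2\,e^{\eta(2a+1)}.
\]
Because $\big(\frac{2j+1}{2j}\big)^2\le\frac{2j+1}{2j-1}$, we also have
\[
\frac{R_B}{R_A}=4^m\prod_{j=a+1}^b\frac{2j-1+2\delta}{2j}\le4^m(B/A)^{\delta/2}.
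\]
Using $e^{2\eta}<8$ and $2a=n-m$ we obtain
\[
q^2K\le2(1+\rho)^2(B/A)^{\delta/2}\,4^me^{2\eta(n-m)}.
\]
Since $n\log6-m\log4-2\eta(n-m)\ge E_2$, comparison with \eqref{eq:lower} proves \eqref{eq:II}.
\end{proof}

\subsection{Ruling out each range of $m$}

If $m\le\theta l$ with $\theta^2\le2/3$, then $r\ge(\frac23-\theta^2)\frac l2\ge22-33\theta^2$.

Case (i): $m\le l/3$. Here $r>18$ and $\frac12\le\rho\le2$. From $m\le(n+1)/3$ we get $E_1\ge0.059n-0.18>3$. The left hand side of \eqref{eq:I} exceeds $360$, while the right hand side is at most $252$.

Case (ii): $l/3<m\le l/2$. Here $r>13$, $q\ge29$ and $B/A\le3$. The right hand side of \eqref{eq:I} is less than $299$, while $qr>377$. Thus $E_1<0$, which gives $m>0.44n$. The right hand side of \eqref{eq:II} is at most $1792<q^2r$. Thus $E_2<0$, which gives $m<0.42n$.

Case (iii): $l/2<m\le5l/8$. Here $r>9$ and $B/A\le13/3$. By Proposition~\ref{prop:32}, the pair $(n/2,m)$ is congruent to $(1,0)$ or $(2,2)$ modulo $4$. Hence $m\ge n/2+3$ and $E_2\ge0.0585n+2.07>5.9$. The left hand side of \eqref{eq:II} exceeds $9\cdot365=3285$, while the right hand side is at most $112\,(16/3)^2<3186$.

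Case (iv): $m>5l/8$. By \eqref{eq:range}, $r\ge(4m+3)/(2l+1)>5/4$ and $B/A<10$. Moreover $E_2>0.144n>9.5$. The left hand side of \eqref{eq:II} exceeds $\frac54\cdot13000=16250$, while the right hand side is at most $112\cdot121\cdot\sqrt{10}/3<15000$.

Each case is contradictory. Hence $l<66$.

\section{Proof of Theorem \ref{thm:exact}: The case of $l<66$}\label{sec:small}

By Proposition~\ref{prop:32} we have $l\in\{2,5,34,37\}$. If $l=2$ then $m=0$, and if $l=5$ then $m=2$. In both cases $H(z)=1+z/2$, so these two pairs are solutions. By \eqref{eq:range} it remains to exclude
\[
l=34,\ m=0,4,\dots,24\qquad\text{and}\qquad l=37,\ m=2,6,\dots,30 .
\]

\begin{lem}\label{lem:power}
If $b$ is divisible by an odd prime power $p^e>A$, then $H(-2)\neq0$.
\end{lem}

\begin{proof}
Let $1\le k\le a$, so that $v_p(k)<e$. Then $v_p\big(\binom bk\big)\ge e-v_p(k)$. The integer $\lfloor(2k+\delta)/p^j\rfloor$ is even for $1\le j\le v_p(k)$ and vanishes for $j\ge e$. So $v_p(R_{2k+\delta})\le e-1-v_p(k)$ by \eqref{eq:vR}. Thus $v_p(\sigma_k)\ge1$, and $H(-2)\equiv1\pmod p$.
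\end{proof}

The lemma excludes $l=34$ with $m\ge12$, where $A\le22$ and $b=23,25,27,29$. It excludes $l=37$ with $14\le m\le26$, where $A\le23$ and $b=25,27,29,31$. It also excludes $(37,30)$, where $A=7$ and $11\mid b$.

For each of the six remaining pairs, the table gives a prime $p$ and the terms of $H(-2)$ of least $p$-adic valuation. Their sum is computed from \eqref{eq:ratio}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|l}
(l,m)&(a,b)&p&\text{terms of least valuation}\\\hline
(34,0)&(17,17)&31&\sigma_{16}+\sigma_{17}=\frac{560}{561}\,\sigma_{16}\\
(34,4)&(15,19)&29&\sigma_{15}\\
(34,8)&(13,21)&23&\sigma_{12}+\sigma_{13}=\frac{316}{325}\,\sigma_{12}\\
(37,2)&(17,19)&31&\sigma_{15}+\sigma_{16}+\sigma_{17}=\frac{19339}{19635}\,\sigma_{15}\\
(37,6)&(15,21)&31&\sigma_{15}\\
(37,10)&(13,23)&3&\sigma_{13}
\end{array}
\]
In the first five rows $b<p\le A$. So for $k\le a$ we have $v_p(\sigma_k)=-1$ if $2k+\delta\ge p$, and $v_p(\sigma_k)=0$ otherwise. In the last row $v_3(R_{27})=3$ and $3\nmid\binom{23}{13}$. So $v_3(\sigma_{13})=-3$, whereas $v_3(\sigma_k)\ge-2$ for $k<13$. The three fractions in the table are $p$-adic units. Thus the terms of least valuation do not cancel, and $H(-2)\ne0$ in every row. This completes the proof of Theorem~\ref{thm:exact}.\qed

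\section{Proof of Theorem \ref{thm:finite}}

By parity we may assume that $0<\xi<1$. Suppose that $P_l^m(\xi)=0$ for infinitely many pairs, and let $l\to\infty$ along them. Implied constants may depend on $\xi$. By Lemma~\ref{lem:Q} we have $m^2<l(l+1)(1-\xi^2)$, so
\begin{equation}\label{eq:Alarge}
\liminf A/l>0 .
\end{equation}

\subsection{The product formula}

Let $F=\Q(\zeta)$. Every conjugate of $\zeta$ is a root of $H$. It is therefore negative and corresponds to a root of $P_l^m$ in $(0,1)$, and this root does not depend on $(l,m)$. Write $\langle\cdot\rangle_\infty$ and $\langle\cdot\rangle_p$ for the averages over all embeddings of $F$ into $\R$ and into $\overline{\Q}_p$, respectively. The product formula says that $\langle\log|\alpha|\rangle_\infty=-\sum_p\langle\log|\alpha|_p\rangle_p$ for $\alpha\in F^\times$. Define
\[
\mu=\big\langle\log(1-\zeta/4)\big\rangle_\infty>0,\qquad h=\sum_p\big\langle\log\max(1,|\zeta|_p)\big\rangle_p\ge0 .
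\]

\begin{lem}\label{lem:height}
$\mu+h/5\ge\log(5/4)$.
\end{lem}

\begin{proof}
By the inequality of the arithmetic and geometric means, $4+|\zeta|\ge5|\zeta|^{1/5}$ in every real embedding. By the product formula, $\langle\log|\zeta|\rangle_\infty\ge-h$.
\end{proof}

Proposition~\ref{prop:real} and Lemma~\ref{lem:Q}, applied to each conjugate, give
\[
\langle\log K\rangle_\infty\ge l(\log4+\mu)-O(\log l).
\]
For large $l$, every prime $p>\sqrt{2l}$ is unramified in $F$, is good for all embeddings, and satisfies $p^2>B$. For the other primes we use \eqref{eq:crude} and get
\[
-\sum_{p\le\sqrt{2l}}\big\langle\log|K|_p\big\rangle_p\le-2ah+O(\sqrt l\log l).
\]
The product formula for $K$ now yields
\begin{equation}\label{eq:T}
l(\log4+\mu)+Ah\le T+o(l),\qquad T:=\sum_{p>\sqrt{2l}}\langle v_p(K)\rangle_p\log p .
\end{equation}

\subsection{The case of $B\le9A$}

Let $|J|$ be the total length of the set $J$. Proposition~\ref{prop:good} and the prime number theorem give
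\[
T\le A/2+B-|J|+o(l).
\]
We claim that $|J|\ge B/5-3A/10$. This is trivial for $B\le3A/2$. In the remaining range it follows from
\[
|J|\ge\begin{cases}
B/3-A/2&\text{if }3A/2\le B\le2A,\\
B/12+(B/2-A)&\text{if }2A\le B\le3A,\\
B/6&\text{if }3A\le B\le9A.
\end{cases}
\]
Hence $T\le\frac45(A+B)+o(l)=\frac85l+o(l)$.

On the other hand $A\ge l/5$. By Lemma~\ref{lem:height}, the left hand side of \eqref{eq:T} is then at least $l\log5$. Since $\log5>1.609>8/5$, only finitely many of our pairs satisfy $B\le9A$.

\subsection{The case of $B>9A$}

We use \eqref{eq:U2}, the bound $R_k\le k2^k$ and the prime number theorem:
\[
T\le\log(R_AR_B)+2\sum_{p\le a}\log p\le l\log4+A+o(l).
\]
Here $l>5A$, so Lemma~\ref{lem:height} and \eqref{eq:T} give
\[
5A\log(5/4)\le l\mu+Ah\le A+o(l).
\]
Since $5\log(5/4)>1.1$, infinitely many such pairs would force $A=o(l)$ along them, contrary to \eqref{eq:Alarge}. This completes the proof of Theorem~\ref{thm:finite}.\qed

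\begin{rem*}
Equality holds in Lemma~\ref{lem:height} for $\zeta=-1$, that is, for $\xi=1/\sqrt5$. This number is a root of both $P_3^1$ and $P_{14}^{10}$, for which $H$ equals $1+z$ and $(1+z)(1+11z)$, respectively.
\end{rem*}

\section{From Legendre functions to cones and circles}\label{sec:cones}

The reduction below is standard (see \cite{Armitage} and \cite[\S8]{MWW}).

\begin{proof}[Proof of Corollaries \ref{cor:three}, \ref{cor:cones} and \ref{cor:sphere}]
Let $u$ be harmonic in the unit ball of $\R^d$ and vanish on $\{x_d=\xi|x|\}$. Expand $u=\sum u_k$ in homogeneous harmonic polynomials. Restricting to the rays of the cone shows that each $u_k$ vanishes on the cone. At the point $(\omega\sin\theta,\cos\theta)$ of the unit sphere we have
\[
u_k=\sum_{j=0}^k(\sin\theta)^j\,C_{k-j}^{(j+(d-2)/2)}(\cos\theta)\,Y_{k,j}(\omega),
\]
where $C_i^{(\nu)}$ is the Gegenbauer polynomial and $Y_{k,j}$ is a spherical harmonic of degree $j$ on $S^{d-2}$. For odd $d$ this Gegenbauer polynomial is a nonzero multiple of $d^mP_l/dx^m$, with $l=k+\frac{d-3}2$ and $m=j+\frac{d-3}2$. Spherical harmonics of distinct degrees are linearly independent. Hence $Y_{k,j}=0$ unless $P_l^m(\xi)=0$, and Corollary~\ref{cor:cones} follows from Theorem~\ref{thm:finite}.

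For $d=3$ and $\xi=1/\sqrt3$, Theorem~\ref{thm:exact} leaves only $(k,j)=(2,0)$ and $(5,2)$. Since $P_2$ and $P_5''/x$ are multiples of $3x^2-1$, these modes span the space displayed in Corollary~\ref{cor:three}, all of whose elements vanish on $Z$.

Finally, an eigenfunction on $S^2$ which vanishes on $\gamma$ vanishes on the whole circle, by analyticity. Its homogeneous harmonic extension then vanishes on a circular cone. After a rotation, Corollary~\ref{cor:sphere} follows from Corollary~\ref{cor:cones}.
\end{proof}

\section{Auxiliary Lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:PH}]
By the Holt--Ille transformation \cite[\S2]{MWW},
\[
P_l^m(x)=\beta\,x^\delta(1-x^2)^{(l-\delta)/2}H(z)
\]
for some constant $\beta$. Letting $x\to0$ and using Rodrigues' formula, we find
\[
|\beta|=\left|\frac{d^{m+\delta}P_l}{dx^{m+\delta}}(0)\right|=\frac{(2b+2\delta)!}{2^l\,a!\,(b+\delta)!}=\frac{B!}{2^{l-\delta}a!\,b!}\,.
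\]
Thus $\beta^2=4^{\delta-l}NR_AR_B$. It remains to substitute $(1-x^2)/4=1/(4-z)$ and $x^2=-z/(4-z)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:series}]
We have $\sum_jR_{2j+\delta}t^j=(1-4t)^{-c}$. Applying $\frac{t^k}{k!}\frac{d^k}{dt^k}$ gives
\[
\sum_j\binom jkR_{2j+\delta}\,t^j=R_{2k+\delta}\,t^k(1-4t)^{-c-k}.
\]
Multiply by $\binom bkz^k/R_{2k+\delta}$ and sum over $k$. The right hand side becomes $(1-4t)^{-c}\big(1+\frac{zt}{1-4t}\big)^b$, as claimed. This series has coefficients in $\Z[z]$, so $R_AH_{a,b}\in\Z[z]$. We did not use $a\le b$, and so also $R_BH=R_BH_{b,a}\in\Z[z]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
Let $C=d^mP_l/dx^m$ and $w=(1-x^2)^m$. All integrals in this proof are over $[-1,1]$. By Lemma~\ref{lem:PH},
\[
C(x)=\alpha\,x^\delta G(s),\qquad\text{where }\ 4^m\alpha^2=NR_AR_B .
\]
Since $1-4s=x^2$, the number $M(Gf)$ is a constant multiple of $\int wC\,x^\delta f(s)\,dx$. By orthogonality it vanishes when $\deg f<a$. Taking $f=(s^a-s_0^a)/(s-s_0)$ gives the first identity.

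For the second, let $U=C/(x-\xi)$, and write $(1-x^2)C'=(1-\xi^2)C'(\xi)+(x-\xi)V$ with a polynomial $V$. Then
\[
\big((1-x^2)wCU\big)'=(1-\xi^2)C'(\xi)\,wU+wC\big(V+(1-x^2)U'-2(m+1)xU\big).
\]
The last bracket is a polynomial of degree $A$. Its leading coefficient is that of $C$ multiplied by $-A-(A-1)-2(m+1)=-(2l+1)$. We integrate and use orthogonality:
\[
(1-\xi^2)C'(\xi)\int wU\,dx=(2l+1)\int wC^2dx=2N .
\]
Now $U=-\frac\alpha4x^\delta(x+\xi)Y(s)$, and the even part of $x^\delta(x+\xi)$ is $\xi^{1-\delta}x^{2\delta}$. Hence
\[
\int wU\,dx=-\frac\alpha2\,4^m\xi^{1-\delta}M(Y),\qquad C'(\xi)=-\frac\alpha2\,\xi^{1+\delta}s_0^{a-2}H'(\zeta).
\]
Substituting these, together with $1-\xi^2=4s_0$ and $\xi^2=-\zeta s_0$, we obtain $\zeta R_AR_BH'(\zeta)\,s_0^aM(Y)=-2$.
\end{proof}

\end{document}
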